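\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\s}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
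\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GKdim}{GKdim}

\begin{document}

\title{Simple quotients of rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the rational Cherednik algebra of a complex reflection group at $t=1$, with arbitrary parameter. We prove that every simple quotient of $H$ is Morita equivalent to another rational Cherednik algebra, possibly twisted by a $2$-cocycle. Its group is the inertia group of a cuspidal datum. More generally, every prime quotient of $H$ is an order equivalent to a matrix ring over such an algebra. These results are quantum counterparts of Bonnaf\'e's conjecture on the symplectic leaves of Calogero--Moser spaces.

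Along the way, we show that every simple quotient of an arbitrary symplectic reflection algebra at $t=1$ is Calabi--Yau and has finite global dimension. We give applications to quantum Hamiltonian reduction and to shift operators for generalized Calogero--Moser systems.
\end{abstract}

\maketitle

\section{Introduction}

The rational Cherednik algebra $H=H_{1,c}(W)$ of Etingof and Ginzburg \cite{EG} produces relatives of the Calogero--Moser system in two ways. One can pass to a subalgebra, which leads to the angular and the confined systems. One can also pass to a quotient, which leads to the generalized systems of Feigin \cite{Feigin} and to their spin versions \cite{FVV}.

The subalgebras were studied by Bellamy, Feigin and Hird \cite{BFH}. They identified the associated graded algebras and deduced the Auslander--Gorenstein and Cohen--Macaulay properties. They also proved that the quantum Hamiltonian reduction of $H$ by its grading torus has finite global dimension for Weil generic parameters.

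In this article we ask the corresponding questions for the quotients. Proper quotients exist only at special parameters, and their associated graded algebras are unknown in general. The primitive ideals have been parametrized \cite{Ginzburg,Losev}, and the structure of a quotient along the open stratum of its support is understood \cite{BE,Losev,Wilcox}. Our aim is to identify the quotient globally.

A \emph{cuspidal datum} is a pair $(W',N)$, where $W'\subset W$ is a parabolic subgroup and $N$ is a simple finite-dimensional module over the rational Cherednik algebra of $W'$. Every prime ideal of $H$ comes from such a datum. Let $\h$ be the reflection representation of $W$, let $\fa=\h^{W'}$, and let
\[
\Xi\subset N_W(W')/W'
\]
be the stabilizer of the isomorphism class of $N$. This group acts faithfully on $\fa$, but it need not be generated by reflections. The operators that intertwine $N$ with its twists define a $2$-cocycle $\psi$ on $\Xi$. We write $H_k^{\psi}(\Xi,\fa)$ for the twisted rational Cherednik algebra with parameter $k$. If $\psi$ is trivial then this is an ordinary rational Cherednik algebra. By \cite{LSA}, that is always the case when $W$ is a Coxeter group.

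\subsection*{Simple quotients}

Our main result is the following.

\begin{thm*}(\ref{thm:morita})
Let $J$ be a maximal ideal of $H$, with cuspidal datum $(W',N)$. Then $H/J$ is Morita equivalent to $H_k^{\psi}(\Xi,\fa)$ for some parameter $k$.
\end{thm*}

In particular, $H/J$ is Auslander regular and Cohen--Macaulay, and its Grothendieck group is that of the twisted group algebra $\C_\psi\Xi$. The parameter $k$ is read off from the indicial equations of ordinary differential operators; see \eqref{eq:mu}. The proof does not use the classification of reflection groups.

For example, let $W=\s_n$ and let $c$ be rational with denominator $\ell\ge2$. Write $n=a\ell+b$ with $0\le b<\ell$. The maximal ideal of $H$ has $W'=\s_\ell^{\,a}$ \cite{Losev}. Hence the simple quotient is Morita equivalent to a rational Cherednik algebra of $\s_a\times\s_b$.

\subsection*{Prime quotients}

For an ideal that is not maximal, Morita equivalence is replaced by equivalence of orders. Recall that two orders $S,S'$ in the same ring of fractions are \emph{equivalent} if $aSb\subset S'$ and $a'S'b'\subset S$ for some units $a,b,a',b'$ \cite[Chapter~3]{MR}. The commutative model is the relation between an affine domain and its normalization.

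\begin{thm*}(\ref{thm:orders})
Let $P$ be a prime ideal of $H$, with cuspidal datum $(W',N)$, and let $m=[W:W']\dim N/|\Xi|$. For some $k$, the rings $H/P$ and $\Mat_m(H_k^{\psi}(\Xi,\fa))$ are equivalent orders.
\end{thm*}

The two orders are linked by a Harish-Chandra bimodule. We use it to construct shift operators between the restricted Calogero--Moser system of any cuspidal datum and the Calogero--Moser system of $\Xi$ (Corollary~\ref{cor:shift}). We also show that the Morita equivalence descends to generic quantum Hamiltonian reductions (Corollary~\ref{cor:reduction}).

\subsection*{Homological properties}

To pass from equivalent orders to Morita equivalence, we need to know in advance that $H/J$ has finite global dimension. This property is not usually inherited by quotients. We prove it for all symplectic reflection algebras.

\begin{thm*}(\ref{thm:smooth})
Let $S$ be a simple quotient of a symplectic reflection algebra at $t=1$. Then $S$ is a homologically smooth Calabi--Yau algebra of dimension $\GKdim S$. In particular, its global dimension is at most $\GKdim S$.
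\end{thm*}

The idea is that contraction with the symplectic form acts as a Lefschetz operator on $S\ot^L_HS$, and splits off a copy of $S$. This imitates Deligne's splitting criterion \cite{Deligne}. We have not proved the analogues of the first two theorems for general symplectic reflection algebras, because our argument uses Dunkl operators.

\subsection*{Earlier work}

At $t=0$, Bellamy \cite{Bellamy} reduced the finite-dimensional quotients of the Cherednik algebra to cuspidal ones. Bonnaf\'e \cite[Conjecture~B]{Bonnafe} conjectured that the normalized closure of a symplectic leaf of a Calogero--Moser space is a Calogero--Moser space; see \cite{BMS} for wreath products. Our first two theorems are analogues of that statement at $t=1$. Their proofs are independent of it.

At $t=1$, modules with minimal support in type $A$ were described in \cite{Wilcox,EGL}. The closest general result is due to Losev and Shelley-Abrahamson \cite{LSA}. They attach to a cuspidal datum a subquotient of category $\mathcal O$ and describe it by a generalized Hecke algebra of $\Xi$. Our reduction to corank one is modelled on theirs, and Lemma~\ref{lem:mu} is an algebraic counterpart of their result on the degree of the monodromy relation. Finally, Berest and Chalykh \cite{BC} relate scalar deformed Calogero--Moser operators to one-sided ideals in Cherednik algebras of Coxeter groups. The use of ad-nilpotence in Corollary~\ref{cor:shift} follows their work.

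\subsection*{Outline of the article}

In Section~\ref{sec:filtered} we prove a criterion for a bimodule to be a progenerator. Twisted Cherednik algebras are introduced in Section~\ref{sec:twisted}. In Section~\ref{sec:prime} we realize each prime quotient by matrix differential operators. Their poles are bounded in Section~\ref{sec:rankone} when $\dim\fa=1$, and in Section~\ref{sec:orders} in general. Section~\ref{sec:smooth} treats the homological properties of simple quotients. The main theorem and its applications are deduced in Section~\ref{sec:morita}.

\subsection*{Conventions}

The ground field is $\C$. Ideals are two-sided unless stated otherwise. The ring of differential operators on a smooth affine variety $X$ is $D(X)$. We say \emph{degree} for a filtration and \emph{weight} for a grading by an Euler element.

\section{Filtered algebras and bimodules}\label{sec:filtered}

All filtrations are increasing, exhaustive and indexed by $\Z$. Fix a finitely generated, non-negatively graded, commutative algebra $Z$.

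\begin{defn}
A filtered algebra $S$ is \emph{$Z$-finite} if its filtration is bounded below and we are given a graded homomorphism from $Z$ to the centre of $\gr S$ that makes $\gr S$ a finite $Z$-module. Let $S$ and $A$ be $Z$-finite. A filtered $(S,A)$-bimodule $B$ is \emph{Harish-Chandra} if its filtration is bounded below, the two actions of $Z$ on $\gr B$ agree, and $\gr B$ is a finite $Z$-module.
\end{defn}

Lifting generators from the associated graded shows that $Z$-finite algebras are noetherian, and that Harish-Chandra bimodules are finitely generated on either side. The next lemma is standard.

\begin{lem}\label{lem:ext}
If $B$ is a Harish-Chandra $(S,A)$-bimodule then each $\Ext^j_S(B,S)$ is a finitely generated left $A$-module.
\end{lem}

\begin{proof}
Denote Rees constructions by a subscript $\hbar$, and put $E=\Ext^j_{S_\hbar}(B_\hbar,S_\hbar)$. This is a graded $(A_\hbar,S_\hbar)$-bimodule whose grading is bounded below. The quotient $E/\hbar E$ embeds in $\Ext^j_{\gr S}(\gr B,\gr S)$. The two actions of $Z$ on the latter agree, and it is a finite $Z$-module. Hence $E/\hbar E$ is finitely generated over $\gr A$, and so $E$ is finitely generated over $A_\hbar$. Now set $\hbar=1$.
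\end{proof}

\begin{prop}\label{prop:progenerator}
Let $B\ne0$ be a Harish-Chandra $(S,A)$-bimodule, where $S$ is simple and has finite global dimension. Let $\delta\in S$ be a regular element whose powers form an Ore set. If $S[\delta^{-1}]\ot_SB$ is projective over $S[\delta^{-1}]$, then $B$ is a progenerator over $S$.
\end{prop}

\begin{proof}
Let $j$ be the projective dimension of $B$ over $S$. It is finite, so $E=\Ext^j_S(B,S)$ is non-zero. Suppose that $j>0$. Then $E\ot_SS[\delta^{-1}]=0$, so every element of $E$ is killed on the right by a power of $\delta$. By Lemma~\ref{lem:ext}, a single power kills all of $E$. This contradicts the simplicity of $S$. Thus $B$ is projective. Its trace ideal is non-zero, and therefore equals $S$.
\end{proof}

\section{Twisted rational Cherednik algebras}\label{sec:twisted}

Twisted Cherednik algebras were introduced by Chmutova \cite{Chmutova}. It is convenient for us to define them by Dunkl operators.

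\subsection{The definition}

Let $G\subset GL(\fa)$ be a finite group and $\psi$ a normalized $2$-cocycle on $G$. Let $\Lambda=\C_\psi G$, with standard basis $\{\hat g\}$. Fix a finite $G$-stable set $\cA$ of hyperplanes $K=\Ker\alpha_K$ in $\fa$, containing all reflecting hyperplanes. Let $X$ be the complement of their union and set
\[
\cD=D(X)\rtimes_\psi G.
\]
This ring is simple and noetherian, because $D(X)$ is and $G$ acts by outer automorphisms.

For a subspace $\fb\subset\fa$, let $G_\fb$ be its pointwise stabilizer and let $\Lambda_\fb=\C_\psi G_\fb$. A \emph{parameter} is a family $k=(k_K)_{K\in\cA}$ with $k_K\in\Lambda_K$ and $\hat gk_K\hat g^{-1}=k_{gK}$.

\begin{defn}
The algebra $A=H_k^\psi(G,\fa)$ is the subalgebra of $\cD$ generated by $\C[\fa]$, $\Lambda$ and the operators
\[
\nabla_y=\partial_y+\sum_{K\in\cA}\frac{\alpha_K(y)}{\alpha_K}\,k_K,\qquad y\in\fa.
\]
\end{defn}

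\begin{lem}\label{lem:pbw}
The $\nabla_y$ commute. The monomials $\hat g\nabla^\nu$ form a basis of $A$ as a right $\C[\fa]$-module, and of $\cD$ as a right $\C[X]$-module.
\end{lem}

\begin{proof}
We have $\hat g\nabla_y\hat g^{-1}=\nabla_{gy}$ and, for $x\in\fa^*$,
\[
[\nabla_y,x]=x(y)+\sum_s\gamma_s\,\alpha_s(y)\,x(\alpha_s^\vee)\,\hat s.
\]
Here $s$ runs over the reflections in $G$, with root $\alpha_s$ and coroot $\alpha_s^\vee$, and $\gamma_s\in\C$. The commutator $[\nabla_y,\hat s]$ is a fixed multiple of $\alpha_s(y)\nabla_{\alpha_s^\vee}\hat s$. Hence $[\nabla_y,[\nabla_{y'},x]]$ is symmetric in $y,y'$, and $[\nabla_y,\nabla_{y'}]$ commutes with $\C[\fa]$. It is therefore a function, so it equals its component at $1\in G$. Since $G_K\cap G_{K'}=1$ for $K\ne K'$, only the scalar parts of the $k_K$ contribute to that component. Their contribution vanishes because the forms $d\log\alpha_K$ are closed.

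These relations show that the monomials span. Their principal symbols show that they are independent.
\end{proof}

The scalar parts of the $k_K$ can be removed by an automorphism of $\cD$. So for $\psi=1$ we recover the usual rational Cherednik algebra at $t=1$. In the notation of \cite{BFH}, the parameters are related by $k_K=\sum_{1\ne s\in G_K}\frac{2c_s}{1-\lambda_s}s$.

\subsection{The filtration and the Euler element}

For homogeneous $f\in\C[X]$, give $f\partial^\nu\hat g$ the degree $\deg f+|\nu|$ and the weight $\deg f-|\nu|$. This defines a filtration and a grading on $\cD$. The subalgebra $A$ is graded. For the induced filtration, Lemma~\ref{lem:pbw} gives
\[
\gr A=\C[\fa\times\fa^*]\rtimes_\psi G\ \subset\ \gr\cD=\C[X\times\fa^*]\rtimes_\psi G.
\]
The weights are the eigenvalues of the adjoint action of the Euler element
\[
\eu_A=\sum_ix_i\partial_{y_i}=\sum_ix_i\nabla_{y_i}-\sum_Kk_K\ \in A,
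\]
where $x_i$ and $y_i$ are dual bases.

\subsection{Parabolic subalgebras}

Let $\fb$ be an intersection of hyperplanes from $\cA$. Let $X_\fb$ be the complement of those $K\in\cA$ that do not contain $\fb$. Define $\nabla^\fb_y$ by keeping in $\nabla_y$ only the summands with $K\supset\fb$. Let $A_\fb\subset\cD$ be generated by $\C[X_\fb]$, $\Lambda_\fb$ and the $\nabla_y^\fb$. The following is a form of the Bezrukavnikov--Etingof isomorphism \cite{BE}.

\begin{lem}\label{lem:parabolic}
In $\cD$ we have $\Lambda\cdot A_\fb=A\cdot\C[X_\fb]$ and $A_\fb\cdot\Lambda=\C[X_\fb]\cdot A$.
\end{lem}

\begin{proof}
The difference $\nabla_y-\nabla^\fb_y$ lies in $\Lambda\cdot\C[X_\fb]$. Hence $\Lambda\cdot A_\fb$ is stable under left multiplication by the generators of $A$, and so it contains $A\cdot\C[X_\fb]$. Conversely, $[\nabla^\fb_y,f]\in\Lambda_\fb\cdot\C[X_\fb]$ for $f\in\C[X_\fb]$, and $G_\fb$ preserves $X_\fb$. Hence $A\cdot\C[X_\fb]$ is stable under right multiplication by the generators of $A_\fb$, and so it contains $\Lambda\cdot A_\fb$. The second equality is proved in the same way.
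\end{proof}

\section{Prime quotients}\label{sec:prime}

Let $(W,\h)$ be a complex reflection group, not necessarily irreducible, and let $H=H_{1,c}(W)$, with Euler element $\eu$. The results of this section are close to those of \cite{BE,Losev,Wilcox}. We give direct proofs because the explicit form of the construction is needed later.

\subsection{Induction and restriction}

Apply Section~\ref{sec:twisted} to $W$ and its reflecting hyperplanes. In this case we write $U_\fb$ and $H_\fb$ in place of $X_\fb$ and $A_\fb$. Then $H_\fb$ is the localization to $U_\fb$ of $H_{1,c}(W_\fb)\ot D(\fb)$, where $W_\fb$ acts on the invariant complement to $\fb$ in $\h$.

By Lemma~\ref{lem:parabolic}, $\cP=\C W\cdot H_\fb$ is an $(H,H_\fb)$-bimodule and $\cP^\vee=H_\fb\cdot\C W$ is an $(H_\fb,H)$-bimodule. Both are free of rank $[W:W_\fb]$ over $H_\fb$. They are dual to each other under the pairing that takes the $W_\fb$-component of a product. Therefore the functors
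\[
\Res_\fb L=\cP^\vee\ot_HL=\C[U_\fb]\ot_{\C[\h]}L,\qquad
\Ind_\fb E=\cP\ot_{H_\fb}E=\C W\ot_{W_\fb}E
\]
are exact, and $\Res_\fb$ is left adjoint to $\Ind_\fb$.

\subsection{The bimodule of a cuspidal datum}\label{sec:Q}

Let $W'$ be a parabolic subgroup. Write $\h=\fa\oplus\h'$ as a $W'$-module, with $\fa=\h^{W'}$. Let $H'$ be the Cherednik algebra of $(W',\h')$, and let $N$ be a simple finite-dimensional $H'$-module.

Let $\cA$ be the set of hyperplanes of $\fa$ cut out by the reflections in $W\setminus W'$. Their complement $X=\fa\cap U_\fa$ consists of the points of $\h$ with stabilizer $W'$. Since $(\h')^*$ acts nilpotently on $N$, the space
\[
E=N\ot D(X)=H_\fa\ot_{H'}N
\]
is an $(H_\fa,D(X))$-bimodule. Put
\[
F=\C W\ot_{W'}N,\qquad Q=\Ind_\fa E=F\ot D(X).
\]

For each $g\in\Xi$, choose a representative $n_g\in N_W(W')$. Choose also $\pi_g\in GL(N)$ with $\pi_ga\pi_g^{-1}=n_g(a)$ on $N$ for all $a\in H'$. We take $n_1=1$ and $\pi_1=1$. The formula
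\[
(w\ot v\ot d)\cdot\hat g=wn_g\ot\pi_g^{-1}v\ot g^{-1}(d)
\]
defines an $H$-linear operator on $Q$, because $n_g$ normalizes $H_\fa$ and $\cP n_g=\cP$. By Schur's Lemma these operators multiply according to a $2$-cocycle $\psi$. From now on,
\[
\Lambda=\C_\psi\Xi,\qquad\cD=D(X)\rtimes_\psi\Xi.
\]
The right $\Lambda$-module $F$ is free of rank $m=[W:W']\dim N/|\Xi|$, and $Q=F\ot_\Lambda\cD$ is an $(H,\cD)$-bimodule. We obtain a homomorphism
\[
\rho\colon H\to R:=\End_\cD(Q)\cong\Mat_m(\cD),\qquad S:=\rho(H).
\]

The Euler element of $H'$ acts semisimply on $N$, with eigenvalues in a single coset $h_0+\Z$. Give the eigenspace for $h_0+j$ the weight $j$. The $\pi_g$ preserve this grading, so $F$ and $Q$ become graded. For homogeneous $b\in Q$ we have
\begin{equation}\label{eq:euler}
\eu\cdot b=b\cdot(\eu_\fa+h_0+\wt b),
\end{equation}
where $\eu_\fa\in\cD$ is the Euler vector field of $\fa$. We fix a homogeneous $\Lambda$-basis $f_1,\dots,f_m$ of $F$.

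\subsection{Localization}

There is a homogeneous $\delta\in\C[\h]^W$ whose non-vanishing locus on $\fa$ is $X$. To construct one, normalize the equations of the reflecting hyperplanes so that $W$ permutes their $|W|$-th powers. Then take the $j$-th elementary symmetric function of these powers, where $j$ is the number of hyperplanes not containing $\fa$. The adjoint action of $\delta$ on $H$ is locally nilpotent, so its powers form an Ore set.

\begin{prop}\label{prop:localize}
The element $\rho(\delta)$ is invertible in $R$, and $S[\delta^{-1}]=R$.
\end{prop}

\begin{proof}
The element $\delta$ acts on $E$ as the unit $\delta|_\fa$ plus a commuting nilpotent operator. This proves the first claim. Let $R_0=S[\delta^{-1}]$.

The summand $w\ot E$ of $Q$ is killed by a power of the ideal of $w\fa$. The distinct sets $wX$ are closed and disjoint in $\{\delta\ne0\}$. By the Chinese Remainder Theorem, $R_0$ contains the projection $\epsilon$ onto
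\begin{equation}\label{eq:resQ}
\epsilon Q=\Res_\fa Q=\bigoplus_{n\in N_W(W')/W'}n\ot E.
\end{equation}
The open sets $U_\fa$ and $\{\delta\neq0\}$ have the same intersection with $\fa$. Hence $\epsilon R_0\epsilon$ contains the action of $\C[U_\fa]$ on $\epsilon Q$. It also contains the action of $N_W(W')$. On $\epsilon Q$, the operator $\epsilon\nabla_y\epsilon$ differs from $\nabla_y^\fa$ by a sum of terms $sf$, with $s\in N_W(W')$ and $f\in\C[U_\fa]$. Thus $\epsilon R_0\epsilon$ contains the action of $H_\fa$.

The $H'$-module $\epsilon Q$ is a direct sum of twists of $N$. By the density theorem, $R_0$ contains the projection onto its $N$-isotypic part $Q_1=N\ot\cD$. On $Q_1$, the algebra $H_\fa$ acts as all of $\End(N)\ot D(X)$, and $n_g$ acts as $\pi_g\ot\hat g$. So $R_0$ contains $\End_\cD(Q_1)$. Since $Q$ is a direct sum of $W$-translates of $Q_1$, we get $R_0=R$.
\end{proof}

Since $R$ is simple and $S$ is noetherian, every non-zero ideal of $S$ contains a power of $\delta$. In particular, $\Ker\rho$ is prime. We say that this ideal has \emph{cuspidal datum} $(W',N)$.

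\begin{prop}\label{prop:primes}
Every prime ideal $P$ of $H$ has a cuspidal datum.
\end{prop}

\begin{proof}
Let $L=H/P$. Choose $W'$ minimal such that $\Res_\fa L\ne0$, where $\fa=\h^{W'}$. The stabilizer of a point of $U_\fa\setminus X$ is a proper parabolic subgroup of $W'$. Hence $\Res_\fa L$ is supported on $X$. It is generated by $1\ot1$ under the left action of $\C[U_\fa]$ and the right action of $H$. So it is killed by a fixed power of $(\h')^*$.

Let $\overline H'$ be the image of $H'$ in $\End(\Res_\fa L)$. By Lemma~\ref{lem:pbw}, its weight spaces are finite-dimensional. Its Euler element is therefore algebraic, so only finitely many weights occur. Thus $\overline H'$ is finite-dimensional. It follows that $\Res_\fa L$ has a finite filtration with quotients $N_i\ot M_i$, where $N_i$ is a simple finite-dimensional $H'$-module and $M_i$ is a $D(X)$-module. Let $P_i$ be the ideal with datum $(W',N_i)$. Then a product of the $P_i$ kills $\Ind_\fa\Res_\fa L$, and $\delta$ acts invertibly on this module.

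The kernel of $L\to\Ind_\fa\Res_\fa L$ is an ideal $I$ of $L$ with $\Res_\fa I=0$. Being finitely generated on the right, $I$ is killed on the left by a power of the equation of $\h\setminus U_\fa$. That power is non-zero in the prime ring $L$, so $I=0$. Therefore some $P_i$ lies in $P$, and $P$ contains no power of $\delta$. This forces $P=P_i$.
\end{proof}

\section{Cuspidal data of corank one}\label{sec:rankone}

In this section we assume that $\dim\fa=1$. Let $x$ be a coordinate on $\fa$, let $X=\fa\setminus\{0\}$, and put $h=x\partial$. The group $\Xi$ is cyclic, of order $\ell$ say. So $\Lambda$ is commutative, and its primitive idempotents $\epsilon_i$, for $i\in\Z/\ell$, can be numbered so that $x\epsilon_i=\epsilon_{i+1}x$. We have
\[
\cD=\bigoplus_{n\in\Z}x^n\Lambda[h].
\]
We regard $\Lambda[h]$ as the ring of functions on $\Sigma=\C\times\Z/\ell$. Let $\Z$ act on $\Sigma$ by $(\nu,i)+n=(\nu+n,i+n)$. Then $x^{-n}f(p)x^n=f(p+n)$ for $f\in\Lambda[h]$.

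Identify $R$ with $\Mat_m(\cD)$ using the basis $f_ix^{-\wt f_i}$ of $Q$, which has weight zero. An element of $R$ of weight $n$ then has the form $s=x^nM$, where $M$ is a matrix of functions on $\Sigma$. For $p\in\Sigma$, let
\[
s_p\in\Mat_m(\C[[z]])
\]
be the Taylor series of $M$ at $p$, in the coordinate $z=h-h(p)$. For homogeneous $s$ and $s'$,
\begin{equation}\label{eq:compose}
(s's)_p=s'_{p+\wt s}\,s_p.
\end{equation}

\subsection{The exponents}

Choose a homogeneous $\phi\in\C[\h^*]^W$ of positive degree whose restriction to $\fa^*$ is non-zero. After passing to powers, we may assume that $\phi$ and $\delta$ have the same degree $q$. The series $\delta_p$ is invertible for every $p$, since $\delta$ is a homogeneous unit of $R$. The operator $\rho(\phi)$ has order $q$, with constant scalar leading coefficient. Hence
\[
\rho(\phi)=x^{-q}\Phi,\qquad\Phi=\gamma h^q+\text{lower powers of }h,\qquad\gamma\in\C^\times.
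\]
The indicial polynomial $\det\Phi$ thus has $mq\ell$ zeros on $\Sigma$, counted with multiplicity. For a $\Z$-orbit $O\subset\Sigma$, put
\begin{equation}\label{eq:mu}
\mu(O)=\frac1{mq}\sum_{p\in O}\ord_p\det\Phi,\qquad\text{so that}\qquad\sum_O\mu(O)=\ell.
\end{equation}

Fix $r_0$ such that $|\operatorname{Re}h|<r_0$ at all zeros of $\det\Phi$. Call $p$ \emph{high} if $\operatorname{Re}h(p)\ge r_0$, and \emph{low} if $\operatorname{Re}h(p)\le-r_0$. For high $p$, let $\fI_p$ be the left ideal of $\Mat_m(\C[[z]])$ generated by all $s_p$, where $s\in S$ is homogeneous and $p+\wt s$ is low.

\begin{lem}\label{lem:mu}
Each $\mu(O)$ is an integer, and $\fI_p=z^{\mu(O)}\Mat_m(\C[[z]])$ for every high $p\in O$.
\end{lem}

\begin{proof}
Choose $a$ such that $p-aq$ is low. We first show that $(\phi^a)_p$ generates $\fI_p$. Let $s\in S$ be homogeneous with $p+\wt s$ low. The adjoint action of $\phi$ on $H$ is locally nilpotent. Hence $\phi^bs=s'\phi^a$ for some $b$ and some homogeneous $s'\in S$. The series $(\phi^b)_{p+\wt s}$ is a product of expansions of $\Phi$ at low points, so it is invertible. By \eqref{eq:compose}, $s_p$ is a left multiple of $(\phi^a)_p$.

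Next, let $p'$ and $p=p'+n$ both be high, and let $e_{ij}$ be the matrix units. By Proposition~\ref{prop:localize}, there is $b$ such that $\phi^b\delta^bx^ne_{ij}\in S$ for all $i,j$. The series $u=(\phi^b\delta^b)_p$ is invertible, because it involves $\Phi$ only at high points. By \eqref{eq:compose}, $\fI_p\,u\,e_{ij}\subset\fI_{p'}$ for all $i,j$. Therefore
\[
\fI_p\cdot\Mat_m(\C[[z]])\subset\fI_{p'}.
\]
So $\fI_p$ is a two-sided ideal that depends only on $O$. It is non-zero, and hence is generated by $z^{\mu'}$ for some integer $\mu'\ge0$.

It follows that $(\phi^a)_p$ is $z^{\mu'}$ times an invertible matrix. Taking determinants gives
\[
m\mu'=\sum_{j\in\Z}\ord_{p+jq}\det\Phi.
\]
Summing this identity over $p,p+1,\dots,p+q-1$ yields $\mu'=\mu(O)$.
\end{proof}

The lemma shows that $\mu$ does not depend on $\phi$. It also does not depend on the choice of a weight zero basis of $Q$.

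\subsection{The parameter}

For $k\in\Lambda$, the function $h+k$ has one simple zero on each of the $\ell$ components of $\Sigma$, and these zeros can be prescribed freely. We call $k$ \emph{adapted} if exactly $\mu(O)$ of them lie in $O$, for every orbit $O$. Adapted parameters exist by \eqref{eq:mu}, because every orbit meets every component.

\begin{prop}\label{prop:rankone}
Let $k$ be adapted and let $A=H_k^\psi(\Xi,\fa)$. Then $H\cdot Fx^r\subset Fx^{-r}A$ in $Q$, for all sufficiently large $r$.
\end{prop}

\begin{proof}
Our basis of $Q$ differs from $(f_i)$ by powers of $x$. So it suffices to find $r$ with $x^rSx^r\subset\Mat_m(A)$.

Let $p_1,\dots,p_\ell$ be the zeros of $h+k$. The algebra $A$ contains $x^n\Lambda[h]$ for all $n\ge0$. Since $\nabla=x^{-1}(h+k)$, it also contains
\[
\nabla^n\Lambda[h]=\Big\{x^{-n}f\ :\ f\text{ vanishes on the divisor }\sum_{i=1}^\ell\sum_{j=0}^{n-1}[p_i+j]\Big\}.
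\]
Choose $r$ so that every $p_i+r$ is high and every $p_i-r$ is low. Let $s=x^{-n}M\in S$ be homogeneous. Then $x^rsx^r=x^{2r-n}M(p+r)$. If $n\le2r$ there is nothing to prove. Otherwise we need the entries of $M$ to vanish on the divisor
\[
\sum_{i=1}^\ell\ \sum_{j=r}^{n-r-1}[p_i+j].
\]
Let $p\in O$ be a point of this divisor. Its multiplicity is at most $\mu(O)$, because $k$ is adapted. Moreover, $p$ is high and $p-n$ is low. By Lemma~\ref{lem:mu}, $M$ vanishes at $p$ to order at least $\mu(O)$.
\end{proof}

\section{Equivalence of orders}\label{sec:orders}

We return to an arbitrary cuspidal datum, with the notation of Section~\ref{sec:Q}. Put $\delta_0=\delta|_\fa$. This is a $\Xi$-invariant unit of $\cD$.

\subsection{The choice of parameter}

Let $K\in\cA$ and write $x=\alpha_K$. Decompose $\h=K\oplus\h''$ as a $W_K$-module, and let $H''$ be the Cherednik algebra of $(W_K,\h'')$. Then $(W',N)$ is a cuspidal datum of corank one for $H''$. Its fixed line is $\fa''=\fa\cap\h''$ and its inertia group is $\Xi_K$. We use the same $n_g$ and $\pi_g$ as before. Its twisted group algebra is then $\Lambda_K\subset\Lambda$, and its bimodule is
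\[
Q''=F''\ot D(\fa''\setminus\{0\}),\qquad F''=\C W_K\ot_{W'}N\subset F.
\]
Section~\ref{sec:rankone} provides a function $\mu_K$ on the set of $\Z$-orbits in $\Sigma_K=\C\times\Z/\ell$, where $\ell=|\Xi_K|$.

\begin{lem}\label{lem:parameter}
There is a parameter $k=(k_K)$ for $(\Xi,\fa,\psi)$ such that every $k_K$ is adapted.
\end{lem}

\begin{proof}
For $g\in\Xi$, the map $b\mapsto n_gb\hat g^{-1}$ carries the graded bimodule $Q''$ of $K$ to that of $gK$. It is compatible with conjugation by $n_g$ on the left and by $\hat g$ on the right. Hence conjugation by $\hat g$ carries $\mu_K$ to $\mu_{gK}$. It therefore suffices to find, for one $K$ in each orbit, an adapted $k_K$ that is invariant under the stabilizer of $K$.

Let $gK=K$. Conjugation by $\hat g$ fixes $h$ and commutes with conjugation by $x$. So it acts on $\Sigma_K$ by a translation of the factor $\Z/\ell$. Let $\Gamma$ be the group of translations obtained in this way. It acts freely on the set of components of $\Sigma_K$, and also on $\Sigma_K/\Z\cong\C/\ell\Z$.

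Thus the multiset defined by $\mu_K$ and the set of components each split into $\ell/|\Gamma|$ free $\Gamma$-orbits. Match these orbits in pairs. For each pair, choose a point of $\Sigma_K$ whose $\Z$-orbit and component belong to that pair. The $\Gamma$-translates of the chosen points are the zeros of $h+k_K$ for an adapted, invariant $k_K$.
\end{proof}

We fix such a $k$ and put $A=H_k^\psi(\Xi,\fa)$.

\subsection{Bounding the poles}

\begin{prop}\label{prop:bound}
For all sufficiently large $r$, we have $H\cdot F\delta_0^r\subset F\delta_0^{-r}A$ in $Q$.
\end{prop}

\begin{proof}
Fix $K\in\cA$. As in the proof of Lemma~\ref{lem:parabolic}, the space $\C W_K\cdot H_\fa$ is stable under left multiplication by $H_K$. Hence
\[
Q_K=F''\ot D(X)
\]
is an $H_K$-module, and $Q=\Ind_KQ_K$. The action of $H_K$ on $Q_K$ commutes with the right action of $A_K$. Its restriction to $H''$ extends the action on $Q''\subset Q_K$.

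Let $Y=F''x^{-r}A_K\subset Q_K$. For large $r$, Proposition~\ref{prop:rankone} gives $H''\cdot F''x^r\subset Y$. The algebra $D(K)$ acts on $Q_K$ by left multiplication on $D(X)$, and it commutes with $x$. A function on $U_K$ acts by a matrix with entries in $\C[X_K]$, obtained from its Taylor expansion in the nilpotent variables $(\h')^*$. Here we use that $U_K$ is $W_K$-stable and $U_K\cap\fa=X_K$. Both $D(K)$ and $\C[U_K]$ therefore preserve $Y$. Since $H_K=\C[U_K]\cdot D(K)\cdot H''$, we get $H_K\cdot F''x^r\subset Y$.

Inducing to $W$ gives $H\cdot Fx^r\subset Fx^{-r}A_K$. Now $x$ divides $\delta_0$, and $\delta_0$ commutes with $\Lambda$. By Lemma~\ref{lem:parabolic},
\[
H\cdot F\delta_0^r\ \subset\ F\delta_0^{-r}A_K\ =\ \bigoplus_{i=1}^mf_i\,\delta_0^{-r}A\cdot\C[X_K].
\]
For large $r$ this holds for all $K$ at once. Finally, $\bigcap_K\C[X_K]=\C[\fa]$, so Lemma~\ref{lem:pbw} gives $\bigcap_KA\cdot\C[X_K]=A$.
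\end{proof}

Fix such an $r$ and define the graded $(S,A)$-bimodule $B=H\cdot F\delta_0^r\cdot A$. It satisfies
\begin{equation}\label{eq:sandwich}
F\delta_0^rA\ \subset\ B\ \subset\ F\delta_0^{-r}A.
\end{equation}
Use the basis $(f_i)$ to identify $Q$ with $\cD^m$ and $R$ with $\Mat_m(\cD)$. We filter these spaces, and all their subspaces, by the filtration of $\cD$. Let $Z=\C[\h\times\h^*]^W$. It maps to the centre of $\gr A$ by restriction to $\fa\times\fa^*$, and $\gr A$ is a finite $Z$-module.

\begin{thm}\label{thm:orders}
Let $P$ be a prime ideal of $H$ with cuspidal datum $(W',N)$, so that $H/P=S$. Then $S$ and $\Mat_m(A)$ are equivalent orders. Moreover, $S$ is $Z$-finite and $B$ is a Harish-Chandra $(S,A)$-bimodule.
\end{thm}

\begin{proof}
Put $M=\Mat_m(A)$. Both $S$ and $M$ have $R$ as an Ore localization, so they are orders in the same ring. Let $T=\{t\in R:tB\subset B\}$. This ring contains $S$. By \eqref{eq:sandwich},
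\begin{equation}\label{eq:T}
\delta_0^rM\delta_0^r\ \subset\ T\ \subset\ \delta_0^{-r}M\delta_0^{-r}.
\end{equation}
So the filtrations on $S$, $T$ and $B$ are bounded below. Their associated graded spaces lie in the finite $Z$-modules $\delta_0^{-2r}\gr M$ and $\delta_0^{-r}(\gr A)^m$.

An element $v\in\h\oplus\h^*$ acts on the summand $w\ot E$ of $Q$ as left multiplication by the component of $w^{-1}v$ in $\fa\oplus\fa^*$, plus an operator of degree at most zero. Hence $\rho$ is filtered. If $\tilde z\in H$ has homogeneous symbol $z\in Z$, then the symbol of $\rho(\tilde z)$ in the same degree is the scalar matrix $z|_{\fa\times\fa^*}$. Thus $\gr S$ contains the image of $Z$. It follows that $S$ is $Z$-finite, that $B$ is Harish-Chandra, and that $T$ is a Harish-Chandra $(S,S)$-bimodule.

In particular, $T$ is a finitely generated right $S$-module. By Proposition~\ref{prop:localize}, $\rho(\delta)^jT\subset S$ for some $j$. Together with \eqref{eq:T}, this gives
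\[
\delta_0^rS\delta_0^r\subset M,\qquad\rho(\delta)^j\delta_0^rM\delta_0^r\subset S.\qedhere
\]
\end{proof}

\section{Homological properties of simple quotients}\label{sec:smooth}

In this section $H$ is the symplectic reflection algebra of an arbitrary finite group $G\subset Sp(V,\omega)$. It is the quotient of $TV\rtimes G$ by the relations
\[
[u,v]=t\,\omega(u,v)+\sum_sc_s\,\omega_s(u,v)\,s,\qquad u,v\in V,
\]
at $t=1$. Here $s$ runs over the symplectic reflections. The form $\omega_s$ has kernel $V^s$ and agrees with $\omega$ on the image of $s-1$. Let $\tilde H$ be the algebra defined by the same relations at $t=1+\varepsilon$, where $\varepsilon^2=0$. It is flat over $\C[\varepsilon]$ by \cite[Theorem~1.3]{EG}.

\subsection{The Lefschetz operator}

We recall a construction of Eisenbud \cite{Eisenbud}. It applies to any algebra equipped with a flat deformation over $\C[\varepsilon]$. Given a projective resolution, lift its terms to projective modules over the deformation, and lift its differential to a map $\tilde d$. Then $\tilde d^2=\varepsilon\theta$, where $\theta$ is a chain map of degree $-2$.

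Suppose that $\tilde f$ lifts a comparison map $f$ between two resolutions. Write $\tilde d'\tilde f-\tilde f\tilde d=\varepsilon g$. Then $\theta'f-f\theta=d'g+gd$. So the induced operators
\[
\theta\colon\Tor_j\to\Tor_{j-2}
\]
are independent of all choices. By construction they are compatible with flat base change, provided that the base change lifts to the deformations.

Let $v_i$ be a basis of $V$, and let $\iota_i$ be the contractions of $\wedge V$ with the dual basis. For an $H$-module $Y$, the Koszul complex has terms $\cK_j(Y)=H\ot_{\C G}(\wedge^jV\ot Y)$ and differential
\[
d(a\ot\xi\ot y)=\sum_i\big(av_i\ot\iota_i\xi\ot y-a\ot\iota_i\xi\ot v_iy\big).
\]
For a skew form $\beta$ on $V$, put $\iota_\beta=\sum_{i<j}\beta(v_i,v_j)\iota_j\iota_i$.

\begin{lem}\label{lem:koszul}
The complex $\cK(Y)$ is a projective resolution of $Y$, and on it $\theta=1\ot\iota_\omega\ot1$.
\end{lem}

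\begin{proof}
Define $\tilde d$ by the same formula, with $a\in\tilde H$. The mixed terms in $\tilde d^2$ cancel, leaving
\[
\tilde d^2(a\ot\xi\ot y)=\sum_{i<j}\big(a[v_i,v_j]\ot\iota_j\iota_i\xi\ot y-a\ot\iota_j\iota_i\xi\ot[v_i,v_j]y\big).
\]
The coefficient of $c_s$ is $a\ot(s-1)\iota_{\omega_s}\xi\ot sy$. It vanishes because $\iota_{\omega_s}\xi\in\wedge V^s$. What remains is $\varepsilon a\ot\iota_\omega\xi\ot y$. In particular $d^2=0$.

For $Y=H$, the associated graded complex is the usual Koszul resolution of $\mathrm{Sym}(V)\rtimes G$. So $\cK(H)$ resolves $H$ by projective bimodules, and $\cK(Y)=\cK(H)\ot_HY$ resolves $Y$.
\end{proof}

\begin{lem}\label{lem:finite}
Let $\dim V=2d$, and let $N,N'$ be simple finite-dimensional $H$-modules. Then $\Tor^H_j(N^*,N')=0$ for $j>2d$, and
\[
\theta^d\colon\Tor^H_{2d}(N^*,N')\to\Tor^H_0(N^*,N')
\]
is an isomorphism.
\end{lem}

\begin{proof}
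These groups are computed by a complex with terms $\Hom_G(N,\wedge^jV\ot N')$. Since $G$ acts trivially on $\wedge^{2d}V$, the top and bottom terms are both $\Hom_G(N,N')$. Under this identification $\theta^d$ is a non-zero scalar. The top homology is $\Hom_H(N,N')$. The bottom homology is dual to $\Hom_H(N',N)$ under the trace pairing. Both vanish unless $N\cong N'$. If $N=N'$, both are one-dimensional, and the map is non-zero because $\operatorname{tr}(\mathrm{id}_N)=\dim N\ne0$.
\end{proof}

\subsection{The self-intersection of a simple quotient}

Let $J$ be a maximal ideal of $H$ and let $S=H/J$. Consider
\[
C=S\ot_H\cK(S),\qquad C_j=S\ot_{\C G}(\wedge^jV\ot S).
\]
This is a complex of finitely generated projective $S$-bimodules, and $\theta$ is a bimodule endomorphism of it. Its homology is $\Tor^H_\bullet(S,S)$. Since $H$ is noetherian, these groups are finitely generated over $S$ on either side.

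\begin{prop}\label{prop:lefschetz}
Let $2d=\dim V-\GKdim S$. Then $\Tor_j^H(S,S)=0$ for $j>2d$, and $\theta^d\colon\Tor^H_{2d}(S,S)\to S$ is an isomorphism.
\end{prop}

We first give a direct proof for rational Cherednik algebras, which is the only case used in Section~\ref{sec:morita}.

\begin{proof}[Proof for rational Cherednik algebras]
Let $(W',N)$ be a cuspidal datum of $J$. By the proof of Theorem~\ref{thm:orders}, $\gr S$ is finite over the image of $Z$ in $\C[\fa\times\fa^*]$. So $\GKdim S=2\dim\fa$ and $d=\dim\h'$. Put
\[
E^*=N^*\ot D(X),\qquad Q^*=E^*\ot_{H_\fa}\cP^\vee=\Hom_{D(X)}(Q,D(X))\cong\Hom_\cD(Q,\cD).
\]
Both $Q$ and $Q^*$ are progenerators over $R=S[\delta^{-1}]$. So the functor $Y\mapsto Q^*\ot_SY\ot_SQ$ on $S$-bimodules is exact.

Suppose that $Y$ is finitely generated on either side. Its left $\delta$-torsion is a sub-bimodule killed by a single power of $\delta$, so it vanishes because $S$ is simple. The same holds on the right. Thus $Y$ embeds in $R\ot_SY\ot_SR$, and the functor does not kill $Y$ unless $Y=0$. It therefore suffices to prove both assertions for the homology of
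\[
Q^*\ot_SC\ot_SQ=E^*\ot_{H_\fa}\Res_\fa\cK(Q).
\]

The complex $\Res_\fa\cK(Q)$ is a projective resolution of $\Res_\fa Q$. The bimodule $\cP^\vee$ lifts to $t=1+\varepsilon$, since Lemma~\ref{lem:parabolic} holds with $\partial_y$ replaced by $t\partial_y$. The flat homomorphism $H'\to H_\fa$ lifts as well. By \eqref{eq:resQ}, $\Res_\fa Q=\bigoplus_nH_\fa\ot_{H'}{}^nN$, where ${}^nN$ is the twist of $N$ by $n$. So the homology is
\[
\Tor_\bullet^{H_\fa}(E^*,\Res_\fa Q)=\bigoplus_n\Tor_\bullet^{H'}(N^*,{}^nN)\ot D(X),
\]
compatibly with $\theta$. Now apply Lemma~\ref{lem:finite} to $H'$.
\end{proof}

\begin{proof}[Proof in general]
We use the following results of Ginzburg and Losev. The associated variety of $S$ is the closure of one symplectic leaf of $V^*/G$ \cite{Ginzburg}. Let $b\in V^*$ lie over that leaf. Write $V=V^{G_b}\oplus V_+$, so that $\dim V_+=2d$. Let $H^+$ be the symplectic reflection algebra of $(G_b,V_+)$.
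\begin{enumerate}
\item[(a)] With $t$ and $c$ as formal variables, the completion at $b$ of the symplectic reflection algebra is isomorphic to a matrix algebra over the completed tensor product of the Weyl algebra of $V^{G_b}$ and the algebra of $(G_b,V_+)$. The isomorphism is linear in these variables \cite[Theorem~1.2.1]{Losev}. The completions are flat \cite[Section~2]{Losev}.
\item[(b)] Under this isomorphism, the completed Rees ideal of $J$ is generated by the Rees ideal of an $N_G(G_b)$-stable proper ideal $J_\dagger\subset H^+$ of finite codimension \cite[Section~3]{Losev}.
\item[(c)] There is an order-preserving map $I\mapsto I^\ddagger$ in the opposite direction. It satisfies $J\subset(J_\dagger)^\ddagger$, and $(I^\ddagger)_\dagger=I$ for every $N_G(G_b)$-stable ideal $I$ of finite codimension \cite[Theorem~1.3.1(1),(2)]{Losev}.
\end{enumerate}
Apply (c) to the radical $I$ of $J_\dagger$. The proper ideal $I^\ddagger$ contains $J$, so it equals $J$. Hence $J_\dagger=I$, and $S^+=H^+/J_\dagger$ is semisimple.

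Let $\hat H$ be obtained by completing the Rees algebra of $H$ at $b$ and inverting $\hbar$. By (a), there are flat homomorphisms $H\to\hat H\leftarrow H^+$. They lift to the first-order deformations, as one sees by specializing the variables $(t,c)$ to $(\hbar^2(1+\varepsilon),\hbar^2c)$. By (b), $\hat HJ=\hat HJ_\dagger$ is a proper two-sided ideal. Let $\hat S$ be the quotient by it. Flat base change gives
\[
\hat H\ot_H\Tor^H_\bullet(S,S)\cong\Tor_\bullet^{\hat H}(\hat S,\hat S)\cong\hat H\ot_{H^+}\Tor_\bullet^{H^+}(S^+,S^+),
\]
compatibly with $\theta$. By Lemma~\ref{lem:finite}, both assertions hold after applying $\hat H\ot_H-$.

Finally, let $Y\ne0$ be an $S$-bimodule that is finitely generated on the right. It is faithful on the left, so $S$ embeds in a finite direct sum of copies of the left module $Y$. Hence $\hat H\ot_HY\ne0$. Applying this to the higher $\Tor$ groups, and to the kernel and cokernel of $\theta^d$, completes the proof.
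\end{proof}

Write $S^e=S\ot S^{\mathrm{op}}$. Recall that $S$ is \emph{homologically smooth} if it has a finite resolution by finitely generated projective $S^e$-modules. It is \emph{Calabi--Yau} of dimension $j$ if, in addition, $\mathrm{RHom}_{S^e}(S,S^e)\cong S[-j]$.

\begin{thm}\label{thm:smooth}
Every simple quotient $S$ of $H$ is homologically smooth and Calabi--Yau of dimension $\GKdim S$. Its global dimension is at most $\GKdim S$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:lefschetz}, the top homology of $C$ is in degree $2d$. In the derived category of $S^e$-modules we therefore have morphisms
\[
\Tor_{2d}^H(S,S)[2d]\longrightarrow C\xrightarrow{\ \theta^d\ }C[2d]\longrightarrow S[2d],
\]
and their composite is an isomorphism. So $S[2d]$ is a direct summand of $C$, and it is also a direct summand of $C[2d]$.

Let $\dim V=2n$. The complex $C$ consists of finitely generated projectives in homological degrees $0,\dots,2n$. Hence $S$ is homologically smooth, of projective dimension at most $2n-2d=\GKdim S$ over $S^e$. This also bounds the global dimension.

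Write $(-)^\vee=\mathrm{RHom}_{S^e}(-,S^e)$. Since $G\subset SL(V)$, the Koszul complex is self-dual, so $C^\vee\cong C[-2n]$. Its cohomology lies in degrees $2n-2d,\dots,2n$, and equals $S$ in degree $2n$. Each of $S^\vee$ and $S^\vee[-2d]$ is a direct summand of $C^\vee$. So $S^\vee$ is concentrated in degree $2n-2d$, where it is a non-zero direct summand of the simple bimodule $S$.
\end{proof}

\section{Morita equivalence and applications}\label{sec:morita}

We return to the rational Cherednik algebra $H$ and to the notation of Section~\ref{sec:orders}.

\begin{thm}\label{thm:morita}
Let $J$ be a maximal ideal of $H$ with cuspidal datum $(W',N)$, and let $k$ be as in Lemma~\ref{lem:parameter}. Then the bimodule $B$ defines a Morita equivalence between $S=H/J$ and $A=H_k^\psi(\Xi,\fa)$. In particular, $A$ is simple.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:orders}, $B$ is Harish-Chandra. By \eqref{eq:sandwich}, $R\ot_SB=Q$, which is projective over $R$. By Theorem~\ref{thm:smooth}, $S$ has finite global dimension. So Proposition~\ref{prop:progenerator} shows that $B$ is a progenerator over $S$.

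It remains to compute its endomorphisms. Each of them extends to an $R$-linear endomorphism of $Q$. Hence
\[
\End_S(B)^{\mathrm{op}}=A':=\{a\in\cD:Ba\subset B\}.
\]
By \eqref{eq:sandwich}, $A\subset A'\subset\delta_0^{-2r}A$. So $\gr A'$ is an order over the normal domain $\C[\fa\times\fa^*]^\Xi$, and it contains $\gr A$. The algebra $\gr A$ is reflexive over this domain. It is Azumaya in codimension one, because $\Xi$ acts freely on $\fa\times\fa^*$ outside codimension two. Thus $\gr A$ is a maximal order \cite{AG}, and $\gr A'=\gr A$. The filtration on $A'$ is bounded below, so $A'=A$.
\end{proof}

\begin{cor}
The algebra $H/J$ is Auslander regular and (GK) Cohen--Macaulay, and $K_0(H/J)\cong K_0(\C_\psi\Xi)$.
\end{cor}

\begin{proof}
These statements are Morita invariant, so it suffices to prove them for $A$. The algebra $\gr A$ is a crossed product of a polynomial ring by a finite group. It is Auslander regular and Cohen--Macaulay, and these properties lift to $A$ as in \cite[Section~6]{BFH}. The last statement is Quillen's theorem for filtered rings \cite[Chapter~12]{MR}.
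\end{proof}

\subsection{Quantum Hamiltonian reduction}

Let $\T=\C^\times$ act through the grading, and let $\zeta\in\C$. The quantum Hamiltonian reduction studied in \cite{BFH} is a direct summand of $H^\T/\langle\eu-\zeta\rangle$. Each maximal ideal $J$ of $H$ defines a quotient of the latter algebra.

\begin{cor}\label{cor:reduction}
For all $\zeta$ outside finitely many cosets of $\Z$, the algebras
\[
(H/J)^\T/\langle\eu-\zeta\rangle\qquad\text{and}\qquad A^\T/\langle\eu_A-\zeta+h_0\rangle
\]
are Morita equivalent.
\end{cor}

\begin{proof}
Let $\mathcal C_\zeta(S)$ be the category of $S$-modules on which $\eu$ acts semisimply, with eigenvalues in $\zeta+\Z$. Define $\mathcal C_\zeta(A)$ in the same way. By \eqref{eq:euler}, tensoring with $B$ and with its inverse $\Hom_A(B,A)$ gives an equivalence $\mathcal C_{\zeta-h_0}(A)\simeq\mathcal C_\zeta(S)$.

The object $S/S(\eu-\zeta)$ represents the exact functor sending $Y\in\mathcal C_\zeta(S)$ to its eigenspace $Y_\zeta$. Its opposite endomorphism algebra is $S^\T/\langle\eu-\zeta\rangle$. Suppose that $Y\ne0$ and $Y_\zeta=0$. Choose $j$ with $|j|$ minimal such that $Y_{\zeta+j}\ne0$. This eigenspace is killed by $\h$ or by $\h^*$. So $\eu$ acts on it as one of two fixed elements of $\C W$, which confines $\zeta$ to finitely many cosets of $\Z$. For all other $\zeta$, the object is a finitely generated projective generator. The same argument applies to $A$.
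\end{proof}

\subsection{Shift operators}

Now let $(W',N)$ be any cuspidal datum. For $\phi\in\C[\h^*]^W$, write $\bar\phi$ for its restriction to $\fa^*$. The $\rho(\phi)$ form a commuting family of matrix operators on $X$. The $\bar\phi(\nabla)\in A$ are the Calogero--Moser integrals of $\Xi$.

\begin{cor}\label{cor:shift}
Let $e\in\C W$ and $e'\in\Lambda$ be idempotents with $eFe'\ne0$. There is a non-zero $b\in eQe'$ such that
\[
\rho(\phi)\,b=b\,\bar\phi(\nabla)\qquad\text{for all }\phi\in\C[\h^*]^W.
\]
\end{cor}

\begin{proof}
The graded space $eBe'$ is non-zero. For a non-zero element $b$ of pure weight, consider $\deg b+\wt b$. This quantity is non-negative on $A$, so by \eqref{eq:sandwich} it is bounded below on $B$. Choose $b\in eBe'$ minimizing it.

Let $\phi$ be homogeneous of degree $q$. The element $\rho(\phi)b-b\bar\phi(\nabla)$ lies in $eBe'$ and has weight $\wt b-q$. Its degree is less than $\deg b+q$, because the two actions of $Z$ on $\gr B$ agree. By minimality it is zero.
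\end{proof}

Suppose that $N$ is the trivial one-dimensional module, so that we may take $\psi=1$. Let $e$ and $e'$ be the symmetrizing idempotents. Then $eQe'=D(X)^\Xi$. Up to a gauge transformation, the $\rho(\phi)$ act on it as the restricted Calogero--Moser integrals of \cite{Feigin}. Thus each of these systems, for any complex reflection group, is intertwined with a Calogero--Moser system of $\Xi$ by a scalar differential operator.

\end{document}
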